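\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\las}{las}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ft}{\widehat}

\title[A barrier to semidefinite programming bounds\dots]
{A barrier to semidefinite programming bounds\\ for sphere packing via locally
consistent linear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
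The linear programming bound for sphere packing, like the sign uncertainty
principle associated with it, uses only pairs of points. In high dimensions
it is exponentially larger than Minkowski's lower bound $2^{-d}$. We prove
that this remains true even if one uses exponentially many points. For every
$R \ge 1$, level $R^d$ of the Lasserre hierarchy in $\R^d$ gives a bound of at
least $c\,d^{-1/4}e^{cd/R^2}2^{-d}$, with an absolute constant $c>0$. Hence no
level of size $e^{O(d)}$ can show that Minkowski's exponent is optimal, and an
upper bound of the form $d^{O(1)}2^{-d}$ would require level at least
$d^{(1/2-o(1))d}$. If Minkowski's exponent is optimal, then the dependence on
$R$ is sharp, and it is matched by exhaustive search in a ball. Up to level
$2^{d/12}$, the bound is at least $2^{-0.949d}$ for large $d$. We also show
that the hierarchy stays exponentially above the Gilbert--Varshamov bound for
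binary codes, and above its analogue for spherical codes, for exponentially
many levels.
\end{abstract}

\maketitle

\section{Introduction}

Upper bounds for packing problems usually come from positivity: certain sums
over the points of a packing are squares, and therefore cannot be negative.
The basic example is the linear programming bound of Cohn and Elkies
\cite{CE} for the sphere packing density $\Delta_d$ in $\R^d$. It is sharp in
dimensions $8$ and $24$ \cite{V,CKMRV}, and it has recently been shown to be
sharp in the plane \cite{O2}. Cohn and Gon\c{c}alves \cite{CG} placed this
bound in a common framework with the sign uncertainty principle of Bourgain,
Clozel, and Kahane \cite{BCK}. They solved the latter problem in twelve
dimensions, and they emphasized the role of summation formulas as obstructions
to improving such bounds.

The asymptotic question raised in \cite{CG} has now been answered
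\cite[Chapter~1]{O1}. Both sign uncertainty constants are
$(1/\pi+o(1))\sqrt{d}$, and the linear programming bound is
\[
\big(\sqrt{e/(2\pi)}+o(1)\big)^d = 2^{-(0.6044\ldots+o(1))d}.
\]
On the other side is Minkowski's bound $\Delta_d \ge 2^{-d}$. Every
improvement of it that we know of, such as the factor of order $d^2$ obtained
by Klartag \cite{K}, is subexponential. Whether
$\Delta_d = 2^{-d+o(d)}$ is a central open problem, and pairs of points cannot
establish it. The natural response is to use triples, quadruples, and so on.
In this paper we determine how many points would be needed.

The standard way to organize these bounds is the Lasserre, or sum of squares,
hierarchy \cite{Las,Lau1}. Let $G$ be a finite graph with vertex set $V$. A
\emph{moment sequence of level $k$} on $G$ is a family of real numbers $y_S$,
indexed by the subsets $S \subseteq V$ with $|S| \le 2k$, such that
\begin{enumerate}
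\item $y_\emptyset = 1$ and $y_S \ge 0$ for all $S$,
\item $y_S = 0$ whenever $S$ contains an edge, and
\item the matrix $(y_{S \cup S'})_{|S|,|S'| \le k}$ is positive semidefinite.
\end{enumerate}
For example, $y_S$ could be the probability that a random independent set
contains $S$.

\begin{problem}[Level $k$ of the hierarchy] \label{problem}
Maximize $\sum_{v \in V} y_{\{v\}}$ over all moment sequences of level $k$ on
$G$.
\end{problem}

The maximum, denoted $\las_k(G)$, is an upper bound for the independence
number. Now let $X$ be a space with a symmetric relation, which we call
\emph{conflict}. Each finite subset $Y \subseteq X$ carries the graph that
joins distinct conflicting points, and we define $\las_k(X)$ to be the supremum
of $\las_k$ over these graphs. For sphere packing we use the torus
$\T_L = \R^d/L\Z^d$, in which two points conflict if their distance is less
than $1$. Writing $B_r$ for a ball of radius $r$ in $\R^d$, we set
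\[
\Delta_{d,k} = \limsup_{L \to \infty}
\frac{\vol(B_{1/2})\,\las_k(\T_L)}{L^d}.
\]
Then $\Delta_{d,1} \ge \Delta_{d,2} \ge \dots \ge \Delta_d$. Our main result is
the following lower bound.

\begin{theorem} \label{thm:main}
There is an absolute constant $c>0$ such that for all $d \ge 2$, all
$R \ge 1$, and all $k \le R^d$,
\[
\Delta_{d,k} \ge c\, d^{-1/4}\, e^{cd/R^2}\, 2^{-d}.
\]
Furthermore, if $d$ is sufficiently large and $k \le 2^{d/12}$, then
\[
\Delta_{d,k} \ge c\, d^{-1/4}\, (4/3)^{d/8}\, 2^{-d}
= 2^{-(0.9481\ldots+o(1))d}.
\]
\end{theorem}

Thus, either there are packings exponentially denser than all known ones, or
no level of size $e^{O(d)}$ finds the correct exponent. Taking $R = k^{1/d}$
also shows that $\Delta_{d,k} \le d^A 2^{-d}$ is possible only if
\[
k \ge (c_A\, d/\log d)^{d/2},
\]
where $c_A>0$ depends only on $A$.

It is worth spelling out which arguments this covers. Suppose
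$f \colon \R^d \to \R$ is a Schwartz function and $y$ is a moment sequence on
$Y \subseteq \T_L$. With $\ft f(\xi) = \int f(x) e^{-2\pi i \langle x,\xi\rangle}\,dx$,
Poisson summation gives
\begin{equation} \label{eq:summation}
\sum_{u,v \in Y} y_{\{u,v\}} \sum_{z \in L\Z^d} f(u-v+z)
= \frac{1}{L^d} \sum_{\xi \in L^{-1}\Z^d} \ft f(\xi)
\sum_{u,v \in Y} y_{\{u,v\}}\, e^{2\pi i \langle \xi, u-v \rangle}.
\end{equation}
The inner sum on the right is nonnegative, and at $\xi=0$ it is at least
$(\sum_v y_{\{v\}})^2$. If $\ft f \ge 0$, $\ft f(0)>0$, and $f(x) \le 0$ for
$|x| \ge 1$, it follows that $\Delta_{d,1} \le \vol(B_{1/2}) f(0)/\ft f(0)$,
which is the Cohn--Elkies bound. In this sense a moment sequence is a summation
formula with positive coefficients, together with a consistent extension to
$2k$ points.

Higher levels impose the kinds of constraints used in three-point bounds
\cite{Sch,BV,CLS} and $k$-point bounds \cite{LMOV}. The full hierarchy was
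developed for compact spaces by de~Laat and Vallentin \cite{LV} and for $\R^d$
by Cohn and Salmon \cite{CS}. Those papers use measures instead of finite
sets, and large bounded regions instead of tori. Both changes only enlarge the
feasible set, so our lower bounds apply to their formulations. Finally, level
$(2\rho+1)^d$ implies \emph{every} inequality that holds for all packings in a
ball of radius $\rho$ (Lemma~\ref{lemma:local}). Theorem~\ref{thm:main}
therefore also applies to local density inequalities of bounded radius, alone
or combined with Fourier analysis.

These local inequalities give a converse.

\begin{theorem} \label{thm:converse}
For all $d \ge 2$, all $R \ge 3$, and all $k \ge R^d$,
\[
\Delta_{d,k} \le 30\, \big(2^d\Delta_d\big)^2\, e^{9d/R^2}\, 2^{-d}.
\]
\end{theorem}

The two theorems together determine the rate of convergence of the hierarchy,
provided Minkowski's exponent is the true one.

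\begin{corollary} \label{cor:rate}
Suppose $\Delta_d = 2^{-d+o(d)}$. There is an absolute constant $c>0$ such that
for each fixed $R \ge 3$, with $k = \lceil R^d \rceil$,
\[
\frac{c}{R^2} \le \liminf_{d \to \infty} \frac1d \log \frac{\Delta_{d,k}}{\Delta_d}
\le \limsup_{d \to \infty} \frac1d \log \frac{\Delta_{d,k}}{\Delta_d}
\le \frac{9}{R^2}.
\]
\end{corollary}

In that case, all the positivity constraints on $R^d$ points do no better, up
to a constant factor in $R$, than exhaustive search in a ball of radius $R$.

The same obstruction appears in coding theory. Let $H$ be the binary entropy
function.

\begin{theorem} \label{thm:codes}
\leavevmode
\begin{enumerate}
\item Fix $0<\delta<1/2$, and let two words in $\{0,1\}^n$ conflict if their
Hamming distance is less than $\delta n$. There exists $c>0$ such that for all
large $n$ and all $k \le 2^{cn}$,
\[
\las_k\big(\{0,1\}^n\big) \ge 2^{(1-H(\delta)+c)n}.
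\]
\item Fix $0<\theta<\pi/2$, and let two points of $S^{d-1}$ conflict if the
angle between them is less than $\theta$. There exists $c>0$ such that for all
large $d$ and all $k \le e^{cd}$,
\[
\las_k\big(S^{d-1}\big) \ge e^{cd} (\sin\theta)^{-d}.
\]
\end{enumerate}
\end{theorem}

In particular, no subexponential level of the hierarchy for binary codes
\cite{Lau2} can prove that the Gilbert--Varshamov rate $1-H(\delta)$ is
optimal, for any $\delta$. The case $\theta=\pi/3$ of the second part concerns
kissing numbers.

Results of this type were previously known for the first level. Torquato and
Stillinger \cite{TS}, and then Scardicchio, Stillinger, and Torquato
\cite{SST}, found pair correlation functions with the exponent $0.7786\ldots$,
and \cite{O1} determined the exact exponent. For binary codes, Samorodnitsky
\cite{Sam} separated Delsarte's bound from the Gilbert--Varshamov bound, and
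Salmon \cite{Sal} determined it at rate $1/2$. We are not aware of an earlier
exponential separation at any level $k \ge 2$ for these problems.

Our construction is algebraic. We scatter random points in space, with
exponentially many conflicts per point but with no small dense clusters of
conflicts. We then attach linear equations over a finite field to the
conflicts, in such a way that each solution selects a packing. The system need
not have any useful solutions, but it appears to have them when viewed on
any $2k$ points. The passage from expanding linear systems to positive
semidefinite moment matrices is due to Grigoriev \cite{G} and Schoenebeck
\cite{Scho}; see also \cite{Tul,KMOW}. Reducing sphere packing to a graph with
small codegrees is the approach to lower bounds in \cite{KLV,CJMS}. What we add
is a linear system that can be placed on any locally sparse graph and selects
a fraction of order $D^{-1/2}$ of its vertices, where $D$ is the maximum
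degree, together with an estimate of the scale up to which Euclidean conflict
graphs are sparse.

These theorems concern methods of proof. They produce no new packings, and they
do not decide whether $\Delta_d = 2^{-d+o(d)}$. They also say nothing about
bounds that use the group structure of a lattice or a linear code, such as
those in \cite{CJJ}. We do not expect the exponent $0.9481\ldots$ to be optimal.

We construct the moment sequences in Section~\ref{section:graphs} and prove
Theorem~\ref{thm:main} in Section~\ref{section:euclidean}.
Section~\ref{section:local} contains the proof of Theorem~\ref{thm:converse},
and Section~\ref{section:codes} treats codes.

\section{Moment sequences on sparse graphs} \label{section:graphs}

All graphs are finite and simple. For a set $F$ of edges, let $n(F)$ be the
number of vertices that meet $F$, and let $\beta(F)$ be its cycle rank. That
is, $\beta(F)$ equals $|F|-n(F)$ plus the number of connected components of
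$F$. We call a graph \emph{$(g,K)$-sparse} if
\[
\beta(F) < |F|/g
\]
for every nonempty set $F$ of at most $K$ edges. In this section, we prove the
following proposition.

\begin{proposition} \label{prop:graph}
Let $G$ be a $(7,168k)$-sparse graph with $N$ vertices and maximum degree at
most $D$, where $D \ge 1$. Then
\[
\las_k(G) \ge \frac{N}{16\sqrt{D}}.
\]
\end{proposition}

The order of magnitude is best possible, since Hoffman's eigenvalue bound gives
$\las_1 \le 2N/\sqrt{D}$ for nonbipartite Ramanujan graphs, which can have
arbitrarily large girth. For Erd\H{o}s--R\'enyi graphs, comparable lower bounds
with additional losses were proved in \cite{JPRTX,KPX} by a different method,
pseudo-calibration.

\subsection{A linear system}

Let $J = \lceil \sqrt{D}\, \rceil$, and choose a prime $q$ with $2J < q < 4J$.
Orient the edges of $G$ arbitrarily. Because $J^2 \ge D$, we can give each edge
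$e$ a label $(j_e,t_e) \in \{1,\dots,J\}^2$ so that the edges leaving any one
vertex have distinct labels. We regard $t_e$ as a nonzero element of $\F_q$.

At each vertex $v$ we place $J+1$ variables $z_v, w_{v,1},\dots,w_{v,J}$ with
values in $\F_q$. To the edge $e$ from $v$ to $u$ we attach the linear form
\[
\phi_e = z_u - z_v - t_e\, w_{v,j_e}.
\]
Define a function of the variables at $v$ by
\[
x_v = \begin{cases}
1 & \text{if $z_v = 0$ and $w_{v,j} \ne 0$ for all $j$, and}\\
0 & \text{otherwise.}
\end{cases}
\]
If $z_u=z_v=0$ and $\phi_e=0$, then $w_{v,j_e}=0$. Hence
\begin{equation} \label{eq:exclusion}
\phi_e = 0 \quad\text{implies}\quad x_u x_v = 0.
\end{equation}
On the other hand, if the variables at $v$ are uniformly distributed, then
\begin{equation} \label{eq:mean}
\E\, x_v = \frac1q \Big(1-\frac1q\Big)^J \ge \frac{1}{2q} \ge \frac{1}{16\sqrt{D}}.
\end{equation}

The \emph{support} of a linear form $a$ is the set of vertices at which some
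variable has a nonzero coefficient in $a$. We write $|a|$ for its size.

\begin{lemma} \label{lemma:expansion}
Let $F$ be a nonempty set of at most $168k$ edges, and let
$a = \sum_{e \in F} c_e \phi_e$ with every $c_e \ne 0$. Then
\[
|a| > 1 + |F|/42.
\]
\end{lemma}

\begin{proof}
Call a vertex \emph{quiet} if it meets $F$ but is not in the support of $a$.
Degrees will refer to $F$. A quiet vertex $v$ has degree at least $2$, because
the coefficient of $z_v$ vanishes.

Suppose that some edge $e \in F$ leaves the quiet vertex $v$. Because the
coefficient of $w_{v,j_e}$ vanishes, a second edge $e' \in F$ leaves $v$ with
$j_{e'}=j_e$, and then $t_{e'} \ne t_e$. If these were the only edges of $F$ at
$v$, we would have
\[
c_e + c_{e'} = 0 \quad\text{and}\quad t_e c_e + t_{e'} c_{e'} = 0,
\]
which would force $c_e=0$. Thus $v$ has degree at least $3$.

Now let each quiet vertex divide one unit equally among its edges in $F$. An
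edge receives at most $1/3$ from its tail and at most $1/2$ from its head, so
there are at most $5|F|/6$ quiet vertices. By sparsity,
\[
n(F) \ge |F| - \beta(F) + 1 > 1 + 6|F|/7.
\]
The lemma follows because $6/7-5/6=1/42$.
\end{proof}

\subsection{Positivity}

Call a linear form $a$ \emph{derivable} if $|a| \le 2k$ and $a$ is a linear
combination of at most $84k$ of the forms $\phi_e$. The zero form is derivable,
as are all scalar multiples of derivable forms.

\begin{lemma} \label{lemma:closure}
If $a$ and $b$ are derivable and $|a+b| \le 2k$, then $a+b$ is derivable. No
nonzero derivable form is supported on a single vertex.
\end{lemma}

\begin{proof}
The form $a+b$ is a combination of at most $168k$ of the forms $\phi_e$. By
Lemma~\ref{lemma:expansion}, at most $42|a+b| \le 84k$ of the coefficients in
this combination are nonzero. The second assertion is immediate from the same
lemma.
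\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Let $S$ be a set of at most $2k$ vertices. By Lemma~\ref{lemma:closure}, the
derivable forms supported in $S$ constitute a vector space. Let $\E_S$ denote
the average over all values of the variables at $S$ on which these forms
vanish, and define
\[
y_S = \E_S\, x^S, \quad\text{where}\quad x^S = \prod_{v \in S} x_v.
\]
Then $y_\emptyset=1$ and $y_S \ge 0$. If $S$ contains an edge $e$, then $\phi_e$
is derivable and supported in $S$, so $y_S=0$ by \eqref{eq:exclusion}. When
$S=\{v\}$, no constraint is imposed, and \eqref{eq:mean} shows that
$y_{\{v\}} \ge 1/(16\sqrt{D})$.

It remains to check positive semidefiniteness. Let $\chi_a = e^{2\pi i a/q}$.
For every form $a$ supported in $S$, orthogonality of characters gives
\begin{equation} \label{eq:characters}
\E_S\, \chi_a = \begin{cases} 1 & \text{if $a$ is derivable, and}\\
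0 & \text{otherwise.} \end{cases}
\end{equation}
On the set of forms with $|a| \le k$, write $a \sim b$ if $a-b$ is derivable.
This is an equivalence relation by Lemma~\ref{lemma:closure}. For $|S| \le k$,
expand $x^S = \sum_a \gamma_S(a) \chi_a$, where $\gamma_S(a)=0$ unless $a$ is
supported in $S$. Since $x^{S \cup S'} = x^S\, \overline{x^{S'}}$, it follows
from \eqref{eq:characters} that
\[
y_{S \cup S'} = \sum_{a \sim b} \gamma_S(a) \overline{\gamma_{S'}(b)}
= \sum_{C} \bigg(\sum_{a \in C} \gamma_S(a)\bigg)
\overline{\bigg(\sum_{b \in C} \gamma_{S'}(b)\bigg)},
\]
where $C$ ranges over the equivalence classes. Thus $(y_{S \cup S'})$ is a Gram
matrix.
\end{proof}

\section{Sparse point sets in Euclidean space} \label{section:euclidean}

To prove Theorem~\ref{thm:main}, we need point sets of high density whose
conflict graphs are sparse. We obtain them by sampling at random and deleting
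the minimal obstructions to sparsity.

\subsection{Critical graphs}

Fix an integer $g \ge 7$. We identify a graph without isolated vertices with
its set of edges, and we call it \emph{$g$-critical} if it is minimal under
inclusion among the nonempty edge sets $F$ with $\beta(F) \ge |F|/g$. A graph is
$(g,K)$-sparse if and only if it has no $g$-critical subgraph with at most $K$
edges.

We will repeatedly use the fact that the edges of a graph that are not bridges
form a set with the same cycle rank as the whole graph.

\begin{lemma} \label{lemma:critical}
Let $F$ be $g$-critical, with $n$ vertices, $m$ edges, and cycle rank $\beta$,
and let $\ell = m/\beta$.
\begin{enumerate}
\item The graph $F$ is connected and has no bridges. In particular,
$n-1 = (\ell-1)\beta$ and $n \le m$.
\item We have $m \ge g(\beta-1)+2$ and $3 \le \ell \le g$. If $\beta \ge 2$, then
$\ell \ge g/2+1$.
\item The number $\tau(F)$ of spanning trees of $F$ is at least $\ell^\beta$.
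\end{enumerate}
\end{lemma}

\begin{proof}
Cycle rank is additive over components and is unchanged by deleting a bridge,
so (1) follows from minimality. Deleting one edge of $F$ leaves a nonempty set
of cycle rank $\beta-1$, and hence $m-1 > g(\beta-1)$. For $\beta \ge 2$, this
yields $\ell \ge g-(g-2)/\beta \ge g/2+1$. For $\beta=1$, the graph is a cycle
and $\ell=m \ge 3$. Since $\ell \le g$ by definition, we obtain (2).

For (3), note that $|F'| \ge \ell\, \beta(F')$ for every $F' \subseteq F$. Delete
$\beta$ edges from $F$ one at a time, never deleting a bridge of the current
graph. After $i$ deletions, the edges that are not bridges form a set of cycle
rank $\beta-i$, so there are at least $\ell(\beta-i)$ choices for the next one.
Thus there are at least $\ell^\beta \beta!$ deletion sequences. Each of them
leaves a spanning tree, and each spanning tree arises at most $\beta!$ times.
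\end{proof}

Part (3) is an elementary case of the entropy bounds for matroid bases in
\cite{AOV}.

\subsection{Random point sets}

We state the sampling step in enough generality to use it again in
Section~\ref{section:codes}. Let $(X,\sigma)$ be a probability space with a
measurable conflict relation, and let $B(x)$ be the set of points that conflict
with $x$. Suppose that $X$ has a second measurable symmetric relation, called
\emph{closeness}, and that every point is close to itself. Given a graph $F$,
assign independent random points of $X$ to its vertices. Let $P(F)$ be the
probability that adjacent vertices always receive conflicting points and that
no two vertices receive close points.

\begin{lemma} \label{lemma:sampling}
Let $N$ be a positive integer and let $p \ge 1/N$. Suppose that
\begin{enumerate}
\item $\sigma(B(x)) \le p$ for all $x$,
\item for all $x$, the points close to $x$ have measure at most $1/(8N)$, and
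\item $P(F) \le n^{1-\beta}(100N)^{1-n}$ for every $g$-critical graph $F$ with at
most $K$ edges, where $n = n(F)$ and $\beta=\beta(F)$.
\end{enumerate}
Then $\las_k(X) \ge \sqrt{Np}/(64p)$ whenever $168k \le K$.
\end{lemma}

\begin{proof}
Choose $N$ independent points, and join two of their indices if the points
conflict. Mark an index if it has degree greater than $4Np$, if its point is
close to another chosen point, or if it belongs to a $g$-critical subgraph with
at most $K$ edges in which no two points are close. The expected numbers of
indices marked for the first two reasons are at most $N/4$ and $N/8$.

A connected graph with $n$ vertices and cycle rank $\beta$ consists of a
spanning tree and $\beta$ more edges. By Cayley's formula, the number of such
graphs with vertices in $\{1,\dots,N\}$ is at most
\[
\frac{N^n}{n!}\, n^{n-2}\, \frac{n^{2\beta}}{\beta!} \le N^n e^{2n} n^{\beta-2},
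\]
where we used $n^j/j! \le e^n$ twice. A critical graph has $n \ge 3$ and
$1 \le \beta \le n/2$. The expected number of indices marked for the third
reason is therefore at most
\[
\sum_{n \ge 3}\ \sum_{1 \le \beta \le n/2}
n \cdot N^n e^{2n} n^{\beta-2} \cdot n^{1-\beta}(100N)^{1-n}
\le N \sum_{n \ge 3} \frac{n}{2}\, e^{2n}\, 100^{1-n} < \frac{N}{8}.
\]

Hence there is an outcome with at least $N/2$ unmarked indices. Their points are
distinct, and the conflict graph on these points is $(g,K)$-sparse and has
maximum degree at most $4Np$. Because $g \ge 7$, Proposition~\ref{prop:graph}
applies and gives the lower bound $(N/2)/(16\sqrt{4Np})$.
\end{proof}

\subsection{The cost of a cycle}

Now let $X=\T_L$ with its uniform measure, let closeness mean equality, and set
$p = \vol(B_1)/L^d$. For $\ell \ge 3$, define
\[
h(\ell) = \log \ell - (\ell-1) \log \frac{\ell}{\ell-1}.
\]
Then $h(3) = \log(4/3)$ and $h(\ell) \ge \log\ell-1$. Moreover, $h$ is concave,
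because
\[
h''(\ell) = \frac{2-\ell}{\ell^2(\ell-1)}.
\]

\begin{lemma} \label{lemma:volume}
Let $d \ge 2$, and let $F$ be as in Lemma~\ref{lemma:critical}. If $L \ge m$,
then
\[
P(F) \le \big(2\sqrt{d}\, p\big)^{n-1} e^{-d\beta h(\ell)/2}.
\]
\end{lemma}

\begin{proof}
Along each edge of a realization of $F$ in $\T_L$, there is a unique
displacement vector of length less than $1$. The sum of these vectors around a
cycle lies in $L\Z^d$ and has length less than $m \le L$, so it vanishes. The
realization therefore lifts to $\R^d$. Translating one vertex to the origin, we
find that $L^{d(n-1)}P(F)$ is at most the volume of the set of
$(x_v) \in (\R^d)^{n-1}$ such that $|x_u-x_v|<1$ for all edges $uv$.

For every $\lambda>0$, this volume is at most
\[
\int_{(\R^d)^{n-1}} \prod_{uv \in F} e^{\pi\lambda(1-|x_u-x_v|^2)}\, dx
= e^{\pi \lambda m} \big(\lambda^{n-1} \tau(F)\big)^{-d/2},
\]
by the matrix-tree theorem. We take $\lambda = d(n-1)/(2\pi m)$. Since
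$m/(n-1) = \ell/(\ell-1)$, $n-1=(\ell-1)\beta$, and $\tau(F) \ge \ell^\beta$, the
right side is at most
\[
\Big(\frac{2\pi e}{d} \cdot \frac{\ell}{\ell-1}\Big)^{d(n-1)/2} \ell^{-d\beta/2}
= \Big(\frac{2\pi e}{d}\Big)^{d(n-1)/2} e^{-d\beta h(\ell)/2}.
\]
Finally, Stirling's formula gives
$\Gamma(d/2+1) \le \sqrt{\pi d}\,(d/(2e))^{d/2} e^{1/(6d)}$, and thus
$(2\pi e/d)^{d/2} \le 2\sqrt{d}\, \vol(B_1)$ for $d \ge 2$.
\end{proof}

\begin{proposition} \label{prop:euclidean}
Let $d \ge 2$, let $g \ge 7$ be an integer, let $\kappa>0$, and set
$\psi(\ell) = h(\ell) - 2\kappa(\ell-1)$. Suppose that $\psi(3) \ge 0$ and that
\[
168k \le e^{d\psi(\ell)/2} \quad\text{for $\ell = g/2+1$ and for $\ell=g$}.
\]
Then
\[
\Delta_{d,k} \ge \frac{e^{\kappa d/2}}{1280\, d^{1/4}}\, 2^{-d}.
\]
\end{proposition}

\begin{proof}
We may assume $e^{\kappa d} \ge 400\sqrt{d}$, since otherwise the conclusion
follows from $\Delta_d \ge 2^{-d}$. Let $K=168k$. By concavity, $\psi \ge 0$ on
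$[3,g]$ and $K \le e^{d\psi/2}$ on $[g/2+1,g]$.

Let $L \ge K$, so that $p \le 1$, and let
$N = \lfloor e^{\kappa d}/(200\sqrt{d}\,p) \rfloor$. Then
$Np \ge e^{\kappa d}/(400\sqrt{d}) \ge 1$. If $F$ is $g$-critical and has at most
$K$ edges, then Lemma~\ref{lemma:volume} and the equation $n-1=(\ell-1)\beta$
show that
\[
P(F) \le \big(2\sqrt{d}\, p\, e^{-\kappa d}\big)^{n-1} e^{-d\beta\psi(\ell)/2}
\le (100N)^{1-n} e^{-d\beta\psi(\ell)/2}.
\]
The last factor is at most $1$ if $\beta=1$, and it is at most
$K^{-\beta} \le n^{1-\beta}$ if $\beta \ge 2$. Thus Lemma~\ref{lemma:sampling}
applies, and
\[
\las_k(\T_L) \ge \frac{e^{\kappa d/2}}{1280\, d^{1/4}\, p}.
\]
To finish, we multiply by $\vol(B_{1/2})/L^d = 2^{-d}p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the first assertion, take $g = \lceil 2520R^2 \rceil$ and $\kappa = 1/(2g)$.
Then $\psi(3) = \log(4/3) - 2/g > 0$. For $g/2 \le \ell \le g$, we have
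\[
\psi(\ell) \ge \log \ell - 2 \ge \log(g/15) \ge \log(168R^2),
\]
and hence $e^{d\psi(\ell)/2} \ge 168R^d$. Proposition~\ref{prop:euclidean} now
gives the desired bound, because $\kappa/2 \ge 1/(10084R^2)$.

For the second assertion, take $g=7$ and $\kappa = \frac14\log(4/3)$. Then
\[
\psi(3)=0, \qquad \psi(9/2) = 0.1210\ldots, \qquad \psi(7) = 0.1579\ldots.
\]
The proposition therefore applies whenever $168k \le e^{0.06d}$. Since
$(\log 2)/12 < 0.058$, this range includes $k \le 2^{d/12}$ when $d$ is large.
\end{proof}

\section{Local inequalities} \label{section:local}

In this section, we prove Theorem~\ref{thm:converse}. We begin with a standard
property of the hierarchy (see \cite{Lau1}), and we include its short proof.

\begin{lemma} \label{lemma:local}
Let $y$ be a moment sequence of level $k$ on $G$, and let $W$ be a set of
vertices whose independent subsets all have size at most $k$. Suppose the real
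numbers $Q_S$, indexed by the independent sets $S \subseteq W$, satisfy
$Q(I) := \sum_{S \subseteq I} Q_S \ge 0$ for every independent set
$I \subseteq W$. Then $\sum_S Q_S\, y_S \ge 0$.
\end{lemma}

\begin{proof}
By M\"obius inversion, we can write $\sqrt{Q(I)} = \sum_{S \subseteq I} b_S$.
Squaring and inverting again shows that
$Q_U = \sum_{S \cup S' = U} b_S b_{S'}$ for each independent $U \subseteq W$.
Because $y_U=0$ when $U$ is not independent,
\[
\sum_U Q_U\, y_U = \sum_{S,S'} b_S\, b_{S'}\, y_{S \cup S'} \ge 0. \qedhere
\]
\end{proof}

Let $M(\rho)$ be the largest number of points in a ball of radius $\rho$ with
all pairwise distances at least $1$. Comparing volumes gives
$M(\rho) \le (2\rho+1)^d$. The next lemma bounds $M(\rho)$ in terms of
$\Delta_d$, with a boundary loss of $e^{d/\rho^2}$ rather than $e^{d/\rho}$.

\begin{lemma} \label{lemma:ball}
Let $\Theta = 2^d\Delta_d$. For all $\rho>0$,
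\[
M(\rho) \le (2e\Theta)^2\, e^{d/\rho^2} \rho^d.
\]
\end{lemma}

\begin{proof}
Let $A$ be such a set of $M=M(\rho)$ points, in the ball centered at the origin,
and let $U$ be the union of the open unit balls about these points. Translate
$A$ by each point of a Poisson process of intensity $1/\vol(U)$, and delete
every point that is at distance less than $1$ from a different translate of
$A$. Each point survives with probability $1/e$. The result is a stationary
random packing with $M/(e\vol(U))$ centers per unit volume, and so
\begin{equation} \label{eq:thinning}
M \le e\Theta\, \frac{\vol(U)}{\vol(B_1)}.
\end{equation}

Define $s>0$ by $e^{ds^2/2} = 2e\Theta$. Each point of $U$ has the form $x+z$ with
$x \in A$ and $|z|<1$. If $\langle x,z \rangle \le s|x|$, then
$|x+z|^2 \le \rho^2+2\rho s+1$. For each $x$, the remaining vectors $z$ lie in a
ball of radius $\sqrt{1-s^2} \le e^{-s^2/2}$, and there are none if $s \ge 1$.
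Therefore
\[
\frac{\vol(U)}{\vol(B_1)} \le (\rho^2+2\rho s+1)^{d/2} + \frac{M}{2e\Theta}.
\]
Combining this inequality with \eqref{eq:thinning} and with
$2s/\rho \le s^2+1/\rho^2$, we obtain
\[
M \le 2e\Theta\, (\rho^2+2\rho s+1)^{d/2}
\le 2e\Theta\, \rho^d\, e^{ds^2/2+d/\rho^2}
= (2e\Theta)^2\, e^{d/\rho^2}\rho^d. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $\rho = (R-1)/2$, so that $\rho \ge R/3$ and $M(\rho) \le k$. Let $L>2\rho$,
and let $y$ be a moment sequence of level $k$ on a finite subset $Y$ of $\T_L$.
If $W$ is the intersection of $Y$ with a ball of radius $\rho$, then
Lemma~\ref{lemma:local} with $Q(I) = M(\rho)-|I|$ shows that
$\sum_{v \in W} y_{\{v\}} \le M(\rho)$. Averaging over the center of the ball
yields
\[
\frac{\vol(B_\rho)}{L^d} \sum_{v \in Y} y_{\{v\}} \le M(\rho).
\]
Thus $\Delta_{d,k} \le M(\rho)/(2\rho)^d$, and the theorem follows from
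Lemma~\ref{lemma:ball} because $(2e)^2<30$.
\end{proof}

Corollary~\ref{cor:rate} follows from Theorem~\ref{thm:converse} together with
Theorem~\ref{thm:main}, applied with $2R$ in place of $R$.

\section{Binary and spherical codes} \label{section:codes}

Lemma~\ref{lemma:volume} is specific to Euclidean space. If we do not ask for
good constants, we can replace it with a bound on the intersection of two
neighborhoods. This is the kind of hypothesis under which Campos, Jenssen,
Michelen, and Sahasrabudhe \cite{CJMS} gain a logarithmic factor for genuine
independent sets. For moment sequences, the gain is a power.

\begin{proposition} \label{prop:overlap}
Let $0<p \le 1$ and $\Lambda \ge 200^{14}$. Let $(X,\sigma)$ be a probability
space with conflict and closeness relations, and suppose that for every $x$,
\begin{enumerate}
\item $\sigma(B(x)) \le p$,
\item the points close to $x$ have measure at most $p/\Lambda$, and
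\item $\sigma(B(x) \cap B(x')) \le p/\Lambda$ whenever $x'$ is not close to $x$.
\end{enumerate}
Then $\las_k(X) \ge \Lambda^{1/28}/(1000p)$ for all $k \le \Lambda^{1/14}/168$.
\end{proposition}

\begin{proof}
Let $F$ be $7$-critical, with $n$ vertices, $m$ edges, and cycle rank $\beta$.
We claim that
\begin{equation} \label{eq:overlap}
P(F) \le p^{n-1} \Lambda^{-\beta/2}.
\end{equation}

Let $n_2$ be the number of vertices of degree $2$ in $F$. All other degrees are
at least $3$, so Lemma~\ref{lemma:critical} gives
\[
n_2 \ge 3n-2m = m-3\beta+3 \ge 4\beta-2.
\]
Delete these vertices one at a time, choosing at each step one that lies on a
cycle of the current graph, until no such vertex is left. Suppose that $s$
vertices have been deleted. Each deletion preserves connectivity and lowers
the cycle rank by $1$.

Let $F'$ be the set of edges of the final graph that are not bridges. It has
cycle rank $\beta-s$, and it is a proper subset of $F$ because $s \ge 1$. Hence
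$|F'| \ge 7(\beta-s)$, and at most $7s$ edges of $F$ lie outside $F'$. By the
stopping rule, these include every edge at the $n_2$ vertices of degree $2$, and
there are at least $n_2$ such edges. Thus $7s \ge 4\beta-2$. This implies
$s \ge \beta/2$, directly for $\beta \ge 4$ and by integrality for $\beta \le 3$.

Now choose the points for the final graph along a spanning tree, at a cost of a
factor $p$ for each vertex after the first. Then restore the deleted vertices in
reverse order. Each must conflict with two points that have already been chosen
and are not close, which costs a factor $p/\Lambda$. This proves
\eqref{eq:overlap}.

Let $K=\Lambda^{1/14}$ and $N = \lfloor K/(100p) \rfloor$, so that
$1 \le K/200 \le Np \le K/100$. Since $n-1 \le 6\beta$, every $7$-critical graph
with at most $K$ edges satisfies
\[
n^{\beta-1} (100Np)^{n-1} \le K^{7\beta} = \Lambda^{\beta/2}.
\]
Together with \eqref{eq:overlap}, this verifies hypothesis (3) of
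Lemma~\ref{lemma:sampling}, and hypothesis (2) holds because $8Np \le \Lambda$.
That lemma gives $\las_k(X) \ge \sqrt{K/200}/(64p)$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
We use the uniform measure in both cases.

For binary codes, let $p = 2^{(H(\delta)-1)n}$ and $\lambda = \delta/(1-\delta)<1$,
and write $d_H$ for Hamming distance. If $d_H(x,x')=w$, then
\[
\sigma(B(x) \cap B(x')) \le 2^{-n} \sum_{z \in \{0,1\}^n}
\lambda^{(d_H(z,x)+d_H(z,x'))/2-\delta n}
= p\, \big(4\delta(1-\delta)\big)^{w/2}.
\]
The case $w=0$ shows that $\sigma(B(x)) \le p$. Call two words close if their
distance is less than $\delta n/2$. By the same estimate with $\delta/2$ in place
of $\delta$, the words close to $x$ have measure at most $2^{(H(\delta/2)-1)n}$.
Proposition~\ref{prop:overlap} thus applies for large $n$, with
$\Lambda = 2^{\eta n}$ and
\[
\eta = \min\Big\{H(\delta)-H(\delta/2),\
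\frac{\delta}{4}\log_2 \frac{1}{4\delta(1-\delta)}\Big\} > 0.
\]
Any $c<\eta/28$ will do.

For spherical codes, recall that a cap of fixed angular radius
$\alpha \in (0,\pi/2)$ has measure $(\sin\alpha)^{d} e^{o(d)}$. Let $p$ be the
measure of a cap of radius $\theta$, and call two points close if the angle
between them is less than $\theta/2$. Suppose $x$ and $x'$ are not close, so that
$|x+x'| \le 2\cos(\theta/4)$. Every $z \in B(x) \cap B(x')$ satisfies
$\langle z, x+x' \rangle > 2\cos\theta$. This intersection therefore lies in a
cap of radius $\theta'$, where
\[
\cos\theta' = \frac{\cos\theta}{\cos(\theta/4)}.
\]
Both $\theta/2$ and $\theta'$ are less than $\theta$. Hence
Proposition~\ref{prop:overlap} applies for large $d$ with $\Lambda = e^{\eta d}$,
for some $\eta>0$ depending only on $\theta$, and again any $c<\eta/28$ will do.
\end{proof}

We conclude with two questions. By Theorem~\ref{thm:main} and \cite{O1}, the
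limit
\[
\lim_{k \to \infty}\ \liminf_{d \to \infty}\ \frac1d \log_2 \frac{1}{\Delta_{d,k}}
\]
lies between $0.6044$ and $0.9482$. What is its value? In our construction, the
constraint $\psi(3) \ge 0$ comes from triangles, so improving the upper estimate
substantially should require a linear system that tolerates short cycles.
Second, is there an analogous barrier for lattices and linear codes? Our moment
sequences are supported on random point sets with no additive structure, and we
do not know how to make them compatible with a group law.

\end{document}
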